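# A quantitative Weinstein conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

A contact form of bounded local geometry on a closed 3-manifold has a closed Reeb orbit whose period is at most a constant times the volume. The constant is independent of the manifold and of the contact structure, and the bound is sharp up to a logarithm.

## 1. Introduction

Taubes proved in [T1] that the Reeb vector field of any contact form on a closed 3-manifold has a closed orbit. This article bounds the period of the shortest one.

Let Y be a closed, connected 3-manifold with a smooth contact form λ and contact structure ξ = ker λ. Orient Y by λ∧dλ. Write sys(λ) for the least period of a closed Reeb orbit and vol(λ) for the integral of λ∧dλ.

The problem of bounding sys(λ) by geometric quantities is discussed by Benedetti and Kang [BK], who solve it near the Zoll forms. The volume alone gives no bound: Abbondandolo, Bramham, Hryniewicz and Salomão [ABHS] show that sys²/vol is unbounded on every contact 3-manifold. Some further input is therefore needed. It turns out that purely local input suffices.

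Given Λ ≥ 1, call λ *Λ-tame* if Y has a Riemannian metric for which

- the sectional curvatures are at most Λ in absolute value, and the injectivity radius is at least 1/Λ;
- |λ| + |∇λ| + |∇dλ| ≤ Λ and |λ∧dλ| ≥ 1/Λ.

Every contact form is Λ-tame for some Λ.

**Theorem 1**: *For each Λ there is a constant κ with the following property. Every Λ-tame contact form on every closed, connected 3-manifold obeys*

$$\mathrm{sys}(\lambda)\le\kappa\,\mathrm{vol}(\lambda).$$

*More precisely, suppose that Γ ∈ H₁(Y; ℤ) and that c₁(ξ) + 2PD(Γ) is torsion. Then Γ is the sum of the classes of a non-empty, finite collection of closed Reeb orbits whose periods add up to at most κ vol(λ).*

Classes Γ of this sort always exist. No nondegeneracy is assumed, and κ is independent of the topology of Y, of ξ, and of the spectrum of the metric. One might expect the square root of the volume here, as in the Zoll case. The next theorem shows that the exponent 1 cannot be lowered.

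**Theorem 2**: *There exist Λ, a constant c > 0, and a sequence of Λ-tame contact forms λ_m on closed, connected 3-manifolds, such that vol(λ_m) → ∞ and*

$$\mathrm{sys}(\lambda_m)\ge c\,\mathrm{vol}(\lambda_m)/\log\mathrm{vol}(\lambda_m).$$

The proof of Theorem 1 also makes Irie's closing lemma [I] uniform. The statement uses a notion of Hutchings [H2], [H3]. A *positive deformation* of λ is a smooth family $e^{f_s}\lambda$, s ∈ [0, 1], with f₀ = 0 and with f₁ ≥ 0 not identically zero. Its *support* is the closure of the set where some f_s is non-zero. Its *width* is the Gromov width of the region {0 < t < f₁} in (ℝ × Y, d(eᵗλ)). Define Close^L(λ) to be the infimum of the numbers ε such that every positive deformation of width at least ε has a member with a closed orbit of period at most L that meets the support.

**Theorem 3**: *For each Λ there is a constant κ such that every Λ-tame contact form obeys Close^L(λ) ≤ κ vol(λ)/L whenever L ≥ κ vol(λ).*

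Hutchings proves that limsup L·Close^L(λ) ≤ vol(λ) as L → ∞ with λ fixed. Theorem 3 says when an estimate of this order begins to hold. Other recent refinements of Taubes's theorem, such as the two-or-infinity theorem [LL] and the existence of Birkhoff sections [E], concern the number and arrangement of the orbits. I know of no earlier bound on their periods that is uniform over all contact 3-manifolds.

The proofs use the min-max scheme of [T1] and the isomorphism of [T2] between embedded contact homology and Seiberg-Witten Floer cohomology, in the form given to them in [CHR]. That scheme has two inputs which are not uniform. The first is a bound on the Chern-Simons functional by way of the Green's function for ∗d. The second is the degree of a non-zero Floer class.

Both are handled here by one estimate, Proposition 3.2. It compares the spectral flow with the Chern-Simons functional, with an error proportional to the energy plus the volume. Earlier comparisons have errors $O(r^{31/16})$ [T1] and $O(r^{3/2})$ [CS], regardless of the energy. The use of eta invariants for this purpose is taken from [CS], and the principle that bounded geometry bounds an eta invariant by the volume is due to Cheeger and Gromov [CG]. The new step is to subtract, point by point, the eta density of a model configuration in a different Spin^ℂ structure.

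The results are confined to dimension three; nothing is proved about the Weinstein conjecture in higher dimensions. The constants are not computed, and I do not know whether the logarithm in Theorem 2 can be removed.

The remainder of the article is arranged as follows.

<u>Section 2</u> reduces Theorems 1 and 3 to a bound on spectral invariants, Theorem 2.1, for forms whose higher derivatives are controlled.

<u>Section 3</u> sets up the Seiberg-Witten equations and states Proposition 3.2.

<u>Section 4</u> proves Theorem 2.1, given Proposition 3.2.

<u>Section 5</u> proves Proposition 3.2.

<u>The Appendix</u> proves Theorem 2.

Throughout, c₀ denotes a constant greater than 1 that depends only on Λ and may grow from one appearance to the next. The constants implicit in O(·) are of this same sort. Homology theories have ℤ/2 coefficients.

## 2. Embedded contact homology

**a) Spectral invariants**

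An *orbit set* is a finite set of simple closed Reeb orbits with positive integer weights. Its *action* is the weighted sum of the periods. For nondegenerate λ, the group ECH(Y, ξ, Γ) is the homology of a complex generated by certain orbit sets in the class Γ. It has an endomorphism U of degree −2.

Given a non-zero class σ, let c_σ(λ) be the least L such that σ is represented by a sum of orbit sets, each of action at most L. This number extends by continuity to degenerate forms with kernel ξ. The following facts are used.

1. One has $c_\sigma(e^h\lambda)\le e^{\max h}c_\sigma(\lambda)$ for any smooth function h. See [H1], [HT].
2. The number c_σ(λ) is the action of an orbit set in the class Γ. See [CH].
3. If Uσ ≠ 0, then c_σ(λ) > 0. For nondegenerate λ, this is because U annihilates the empty set. The general case follows from the first fact.
4. Hutchings's elementary spectral invariants 0 = c^{el}_0 ≤ c^{el}_1 ≤ ⋯ of λ obey c^{el}_j ≤ c_σ(λ) whenever U^jσ ≠ 0. If j ≥ 1 and c^{el}_j ≤ L, then Close^L(λ) ≤ c^{el}_j − c^{el}_{j−1}. See [H2].

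**Theorem 2.1**: *Suppose that λ is Λ-tame and that c₁(ξ) + 2PD(Γ) is torsion. For each integer j ≥ 1, there is a class σ ∈ ECH(Y, ξ, Γ) with U^jσ ≠ 0 and*

$$c_\sigma(\lambda)\le c_0\Big(\mathrm{vol}(\lambda)+\sqrt{j\,\mathrm{vol}(\lambda)}\Big).$$

Note that tameness implies vol(λ) ≥ 1/c₀.

***Proof of Theorem 1***: Take j = 1 and use the second and third facts. ∎

***Proof of Theorem 3***: Write v = vol(λ) and let c denote the constant in Theorem 2.1. Let j be the integer part of L²/(4c²v). If L ≥ c₀v, then j ≥ L²/(8c²v) and c^{el}_j ≤ L. One of the first j gaps c^{el}_i − c^{el}_{i−1} is then at most L/j ≤ 8c²v/L. Now use the fourth fact. ∎

**b) Smoothing the contact form**

Fix an absolute integer N, large enough for the finitely many elliptic and interpolation estimates in Section 5.

**Proposition 2.2**: *It suffices to prove Theorem 2.1 when λ is nondegenerate and Y has a metric g with the following properties:*

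- *|λ| = 1 and ∗dλ = 2λ, and the complex structure that g defines on ξ is generic in the sense needed to define ECH.*
- *The injectivity radius is at least 1/c₀. The curvature, the form λ, and their covariant derivatives to order N are bounded by c₀.*

***Proof of Proposition 2.2***: Start with a metric that exhibits tameness. By [CFG, Theorem 1.12], it can be replaced by a uniformly C¹-close metric whose curvature has bounded derivatives to order N + 4. The injectivity radius remains bounded below by [CGT]. The forms λ and dλ remain uniformly Lipschitz.

Cover Y with bounded multiplicity by normal coordinate balls of a fixed radius, and take a subordinate partition of unity {χ_i} with bounded derivatives. Let λ_i be the mollification of λ at scale ε in the i'th chart, and set λ′ = Σχ_iλ_i. Since

$$d\lambda'-d\lambda=\sum\chi_i(d\lambda_i-d\lambda)+\sum d\chi_i\wedge(\lambda_i-\lambda),$$

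both λ′ − λ and dλ′ − dλ are O(ε). Fix ε = 1/c₀, so small that the segment λ_t from λ to λ′ consists of contact forms whose Reeb fields R_t are bounded by c₀. The derivatives of λ′ to order N + 4 are then bounded by c₀. A further small perturbation makes λ′ nondegenerate.

Gray's theorem gives an isotopy φ_t with $\varphi_t^*\lambda_t=e^{h_t}\lambda$ and $\dot h_t=\dot\lambda_t(R_t)\circ\varphi_t$. Thus |h₁| ≤ c₀. By the first fact in Section 2a, Theorem 2.1 for λ′ implies Theorem 2.1 for λ.

Finally, let J be a small generic perturbation of rotation by a right angle in ker λ′, and set g = λ′⊗λ′ + ½dλ′(·, J·). This metric is uniformly equivalent to the smoothed one and has bounded derivatives with respect to it. It therefore has the required properties. ∎

Assume henceforth that λ and g are as in Proposition 2.2. Let V denote the Riemannian volume, so that vol(λ) = 2V and V ≥ 1/c₀.

## 3. The Seiberg-Witten equations

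**a) The equations and the energy**

The conventions are those of [T2, Section 3]. Write the spinor bundle as 𝕊 = E ⊕ EK⁻¹, where c₁(E) = PD(Γ) and K⁻¹ = ξ. Clifford multiplication cl(λ) acts as i on the first summand and as −i on the second. Spinors are written ψ = (α, β). The canonical connection A_K on K⁻¹ is the one for which ψ₀ = (1, 0) is harmonic when E is the product bundle with its product connection A₀.

The bundle det 𝕊 has a flat connection A_♭, because its Chern class is torsion. Given a connection A on E, define the imaginary 1-form b by A_K + 2A = A_♭ + 2b. The equations for 𝔠 = (A, ψ), with parameter r ≥ 1, are

$$*db=r(\psi^\dagger\tau\psi-i\lambda)+i*d\nu,\qquad D_A\psi=0.\tag{3.1}$$

Here ν is a generic 1-form with C^N norm at most 1. A solution is *reducible* if ψ = 0. The solutions are the critical points of

$$\mathfrak a=\tfrac12(\mathrm{cs}-r\mathcal E)+\mathfrak e+r\int_Y\psi^\dagger D_A\psi,$$

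where the gauge invariant functions on the right are

$$\mathrm{cs}=-\int_Y b\wedge db,\qquad \mathcal E=i\int_Y\lambda\wedge db,\qquad \mathfrak e=i\int_Y\nu\wedge db.$$

The function ℰ differs from the usual energy i∫λ∧F_A by a constant of size O(V). Set

$$w=1-|\alpha|^2,\qquad M=V+r\int_Y|w|.$$

The pointwise bounds in the next lemma are those of [T1, Lemma 2.2]. The proof is included to show that the constants are uniform.

**Lemma 3.1**: *If r ≥ c₀, then every solution of (3.1) obeys |ψ|² ≤ 1 + c₀/r and |β| ≤ c₀(|w| + 1/r). Moreover,*

$$M\le\mathcal E+c_0V,\qquad|\mathcal E|+|\mathfrak e|\le c_0M,\qquad M\le c_0rV.$$

***Proof of Lemma 3.1***: The Weitzenböck formula and (3.1) give

$$\nabla^\dagger\nabla\psi+r|\psi|^2\psi+ir\,\mathrm{cl}(\lambda)\psi=O(|\psi|).$$

The maximum principle then bounds |ψ|² by 1 + c₀/r. In particular, w ≥ −c₀/r. Project the equation to the two summands of 𝕊 and write Δ = d†d. This gives, for some c₁ ≤ c₀,

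$$\tfrac12\Delta w+r|\alpha|^2w\ge|\nabla\alpha|^2-c_0(1+|\nabla\beta|),$$

$$\tfrac12\Delta|\beta|^2+r|\alpha|^2|\beta|^2+|\nabla\beta|^2+\tfrac r2|\beta|^2\le\tfrac{c_1}{r}(1+|\nabla\alpha|^2).$$

The function u = |β|² − c₁w/r therefore obeys

$$(\tfrac12\Delta+r|\alpha|^2)u\le c_0/r-\tfrac r2|\beta|^2.$$

At a positive maximum of u, this forces |β|² ≤ c₀/r², and hence u ≤ c₀/r². Thus |β|² ≤ c₀(|w|/r + 1/r²) everywhere, which gives the bound on β.

The first equation in (3.1) now shows that ℰ = r∫(w + |β|²) + O(V) and that ‖db‖_{L¹} ≤ c₀M. The remaining assertions follow. ∎

**b) Spectral flow**

All dimensions, traces and spectral flows below are real ones. Let S denote the operator (a, φ) ↦ (∗da − dφ, ∗d∗a) on imaginary 1-forms and functions. Given a spinor ψ, define the bundle map

$$Z_\psi(a,\phi)=\sqrt2\,(\mathrm{cl}(a)+\phi)\psi.$$

The extended Hessian of 𝔞 at 𝔠 = (A, ψ), as in [T2, (3.7)], is

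$$\mathfrak L_{\mathfrak c}=\begin{pmatrix}S&r^{1/2}Z_\psi^*\\ r^{1/2}Z_\psi&D_A\end{pmatrix}.$$

Spectral flow, written sf, counts an eigenvalue that passes from negative to non-negative as +1. Let ξ₀(D_A) be half the sum of the eta invariant of D_A and the dimension of its kernel. Define

$$\Psi(\mathfrak c)=\xi_0(D_A)+\mathrm{sf}\{\mathfrak L_{(A,s\psi)}\}_{0\le s\le1},\qquad f(\mathfrak c)=\frac{\mathrm{cs}}{4\pi^2}+\Psi(\mathfrak c).\tag{3.2}$$

Along any path of connections, the spectral flow of D_A is the change in ξ₀(D_A) + cs/4π²; this is the Atiyah-Patodi-Singer formula [APS]. Hence f(𝔠) is, up to an additive constant, the spectral flow from a fixed reference operator to 𝔏_𝔠. Note that Ψ is defined for any Spin^ℂ structure, torsion or not.

**Proposition 3.2**: *If r ≥ c₀, then every solution 𝔠 of (3.1), reducible or not, obeys*

$$\Big|f(\mathfrak c)-\frac{\mathrm{cs}}{4\pi^2}\Big|+\dim\ker\mathfrak L_{\mathfrak c}\le c_0\,r^{3/4}M.$$

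The proof is in Section 5. What matters is that the exponent of r is less than 1 and that the right side is linear in M.

**c) Floer homology and min-max**

By [T2] and [T3], there is an isomorphism, compatible with U,

$$\mathrm{ECH}_*(Y,\xi,\Gamma)\cong\widehat{HM}^{-*}(Y,\mathfrak s)=\check{HM}_*(-Y,\mathfrak s),$$

where 𝔰 is the Spin^ℂ structure of 𝕊. Normalize the degree so that a nondegenerate irreducible solution 𝔠 has degree f(𝔠). The degrees then lie in a coset of ℤ in ℝ.

The complexes of [KM] for −Y are defined with a small additional perturbation of (3.1). Their generators are of three sorts: irreducible, boundary-stable and boundary-unstable. These span groups Cᵒ, Cˢ and Cᵘ. The complexes for $\check{HM}$, $\widehat{HM}$ and $\overline{HM}$ are respectively Cᵒ ⊕ Cˢ, Cᵒ ⊕ Cᵘ and Cˢ ⊕ Cᵘ. The perturbed version of 𝔞 is non-decreasing along the trajectories that they count.

For fixed r, the solutions of (3.1) are compact modulo gauge. So when the perturbation is small, each generator lies near a solution 𝔠, which is reducible if the generator is, and the two values of 𝔞 differ by at most 1. With d = dim ker 𝔏_𝔠 + c₀, the degree k of the generator obeys

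$$|k-f(\mathfrak c)|\le d\ \text{ on }C^o,\qquad k\ge f(\mathfrak c)-d\ \text{ on }C^s,\qquad k\le f(\mathfrak c)+d\ \text{ on }C^u.\tag{3.3}$$

This holds because a small perturbation changes the spectral flow by at most the dimension of the kernel, and because the stable and unstable generators over a reducible extend respectively upward and downward in degree.

Two further results are needed. First, since 𝔰 is torsion, $\overline{HM}_*(-Y,\mathfrak s)$ is non-zero and U acts on it invertibly [KM, Section 35.1]. The second is the following.

**Proposition 3.3** ([CHR, Lemma 2.5 and Proposition 2.6], based on [T1] and [T2]): *Let σ be a non-zero class of degree k. Suppose that Cˢ has no generator of degree k + 2 or less when r ≥ R. Then, for r > R outside a discrete set, there is a nondegenerate irreducible solution 𝔠(r) of degree k such that:*

- *The function r ↦ 𝔞(𝔠(r)) extends to a continuous, piecewise smooth function on (R, ∞), with derivative −½ℰ(𝔠(r)).*
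- *The energy i∫λ∧F_A of 𝔠(r) converges to 2πc_σ(λ) as r → ∞.*

The equations in [CHR] have a harmonic form where (3.1) has the curvature of A_K. The two differ by a fixed exact form, which is absorbed into the generic 1-form of [CHR]. This changes only the fixed bound imposed on that 1-form, which plays no role in the conclusions. The two versions of 𝔞 differ by an affine function of r, and this is accounted for by the use of ℰ in the first bullet.

## 4. Proof of Theorem 2.1

**a) The reducible solutions**

A reducible solution has b = −i(½rλ − ν) plus a closed form. Therefore

$$\mathrm{cs}=\tfrac12r^2V+O(rV).$$

Proposition 3.2 and the bound M ≤ c₀rV give

$$f=r^2V/8\pi^2+O(r^{7/4}V),\qquad \dim\ker\mathfrak L=O(r^{7/4}V).$$

Fix r₁ ≤ c₀, large enough for Lemma 3.1 and Proposition 3.2 and such that, by (3.3),

$$\text{every generator of }C^s\text{ has degree at least }r^2V/100\text{ when }r\ge r_1.\tag{4.1}$$

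**b) Non-zero classes of controlled degree**

Bounds of the following kind, with constants that depend on a spectral gap, appear in [LiL] and [L].

**Lemma 4.1**: *There is a number k₀ ∈ [0, c₀V] such that the natural map $i_*:\overline{HM}_k(-Y,\mathfrak s)\to\check{HM}_k(-Y,\mathfrak s)$ is injective for all k ≥ k₀.*

***Proof of Lemma 4.1***: Compute with r = r₁. Then M ≤ c₀V for every solution. Lemma 3.1 and Proposition 3.2 give

$$|\mathfrak a-2\pi^2f|\le c_0V,\qquad \dim\ker\mathfrak L\le c_0V,$$

and |f| ≤ c₀V on the reducibles. By (3.3), three things follow. The group Cᵘ vanishes in degrees above c₀V. Every reducible generator has 𝔞 ≤ c₀V. Every irreducible generator of degree k has 𝔞 ≥ 2π²k − c₀V.

By the exact sequence of [KM, Section 22.2], the kernel of i_* in degree k is the image of the map $p_*:\widehat{HM}_{k+1}\to\overline{HM}_k$. If k ≥ c₀V, then the chains in the domain of p are irreducible, and p counts trajectories from them to reducible generators. There are no such trajectories, since 𝔞 would decrease along them. ∎

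The group $\overline{HM}$ is non-zero and 2-periodic. It therefore has a non-zero class x of some degree k ∈ [k₀ + 2j, k₀ + 2j + 2). Set σ = i_*x. Since U^jx is non-zero and has degree at least k₀, Lemma 4.1 gives U^jσ = i_*U^jx ≠ 0. Note that 0 ≤ k ≤ c₀(V + j).

**c) The energy of the min-max family**

Set $R=r_1+10\sqrt{(k+3)/V}$. By (4.1), Proposition 3.3 applies to σ with this R. Along the resulting family, define

$$\epsilon(r)=\mathrm{cs}+2\mathfrak e-4\pi^2k,\qquad z(r)=\frac{-2\mathfrak a+4\pi^2k}{r}=\mathcal E-\frac{\epsilon}{r}.$$

The function z is continuous and piecewise smooth. The first bullet of Proposition 3.3 gives

$$z'=\frac{\mathcal E}{r}-\frac zr=\frac{\epsilon}{r^2}.$$

Since f(𝔠(r)) = k, Proposition 3.2 and Lemma 3.1 give |ε| ≤ c₀r^{3/4}M. Lemma 3.1 also gives

$$M\le\mathcal E+c_0V\le z+c_0V+c_0r^{-1/4}M.$$

Take r₁ large enough at the outset that the last term is at most M/2. There is then a constant c₂ ≤ c₀ such that y = z + c₂V obeys

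$$M\le2y,\qquad y\le c_0M,\qquad|y'|\le c_0r^{-5/4}y.$$

The function r^{−5/4} is integrable on [1, ∞). Starting from some r₂ ∈ (R, 2R) where 𝔠(r₂) is defined, Gronwall's inequality gives

$$y(r)\le c_0\,y(r_2)\le c_0RV\qquad\text{for all }r\ge r_2.$$

Thus ℰ(𝔠(r)) ≤ c₀RV for all large r. The second bullet of Proposition 3.3 now gives

$$c_\sigma(\lambda)\le c_0RV\le c_0\big(V+\sqrt{jV}\big).$$

This proves Theorem 2.1. ∎

## 5. Proof of Proposition 3.2

By (3.2), the task is to bound Ψ(𝔠) and the dimension of the kernel. The plan is to compare 𝔠 with the *model* 𝔠₀ = (A₀, ψ₀) on the canonical spinor bundle 𝕊₀ = ℂ ⊕ K⁻¹. The bundles 𝕊 and 𝕊₀ need not be isomorphic, but α/|α| identifies them where α ≠ 0.

Unless stated otherwise, this section uses the metric rg. The volume of Y is then r^{3/2}V. The curvatures of the metric and of A_K are O(1/r), as are their derivatives. Also ∇ψ₀ = O(r^{−1/2}), and

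$$\int_Y|w|\le r^{1/2}M.\tag{5.1}$$

The operator L_𝔠 = r^{−1/2}𝔏_𝔠 is the r = 1 version of the Hessian for this metric. Write it as S ⊕ D_A + 𝒵_ψ, where 𝒵_ψ is the off-diagonal part. Set

$$\delta=1/40,\qquad\rho=r^\delta.$$

**a) The solution is usually close to the model**

Define

$$m(x)=r^{-1}+\int_{B(x,1)}|w|.$$

**Lemma 5.1**: *There is a constant m₀ ≥ 1/c₀ such that the following holds when r ≥ c₀. If m(x) ≤ m₀, then |α| ≥ ½ on B(x, ½). Trivialize E there by α/|α| and write A = A₀ + a. Then a and ψ − ψ₀ have C¹⁰⁰ norm at most c₀m(x)^{1−δ} on B(x, ¼).*

***Proof of Lemma 5.1***: In the rescaled metric, (3.1) is an elliptic system modulo gauge with uniformly bounded coefficients. By Lemma 3.1, both ψ and F_A are bounded by c₀. A Coulomb gauge on each unit ball and elliptic bootstrapping then bound the covariant derivatives of ψ and F_A, to order N/2, by c₀.

In particular, w is uniformly Lipschitz. This gives the lower bound on |α| when m₀ is small. In the stated trivialization, a and ψ then have bounded derivatives to order N/2 − 1.

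By Lemma 3.1, the L¹ norm of ψ − ψ₀ = (|α| − 1, β) on B(x, ½) is at most c₀m(x). Interpolation with the high derivative bounds shows that its C¹⁰¹ norm on B(x, ¼) is at most c₀m(x)^{1−δ}, provided that N is large.

Since D_{A₀}ψ₀ = 0, the Dirac equation reads

$$\mathrm{cl}(a)\psi=-D_{A_0}(\psi-\psi_0).$$

As |cl(a)ψ| = |a||ψ|, this can be solved for a, and it gives the bound on a. ∎

**b) Small eigenvalues**

Write q = cl(a) + φ. The Clifford relations give

$$D_A(q\psi)+(Sq)\psi=\sum_j\mathrm{cl}(e^j)\,q\,\nabla_j\psi$$

in any orthonormal frame. Also Z_ψ^*Z_ψ = Z_ψZ_ψ^* = 2|ψ|². Consequently, for any configuration (A, ψ),

$$\|L_{(A,\psi)}u\|^2\ge\|(S\oplus D_A)u\|^2+\int_Y(2|\psi|^2-c_0|\nabla\psi|)\,|u|^2.\tag{5.2}$$

In particular, the model obeys $L_{\mathfrak c_0}^2\ge1$ when r ≥ c₀.

**Lemma 5.2**: *The operator L_𝔠 has at most c₀r^{1/2}M eigenvalues in [−1, 1], counted with multiplicity.*

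***Proof of Lemma 5.2***: Fix a small m₁ ∈ [1/c₀, m₀] and let 𝔅 = {x : m(x) > m₁}. By Lemma 5.1, the quantities 1 − |ψ|², ∇ψ and F_A are small off 𝔅. They are bounded everywhere. Combine (5.2) with the Weitzenböck formulas for S and D_A to get

$$\|L_{\mathfrak c}u\|^2\ge\|\nabla u\|^2+\tfrac32\|u\|^2-c_0\int_{\mathfrak B}|u|^2.$$

If u lies in the span of the eigenvectors in question, then

$$\|\nabla u\|^2+\tfrac12\|u\|^2\le c_0\int_{\mathfrak B}|u|^2.\tag{5.3}$$

Cover 𝔅 by the balls of radius ε about the points of a maximal ε-separated subset. For r ≥ 2/m₁, the integral of |w| over the unit ball about each such point exceeds m₁/2. So by (5.1), there are at most c₀ε⁻³r^{1/2}M balls.

Suppose that u has mean zero on each ball, in the frames given by radial parallel transport. The Poincaré inequality then bounds the right side of (5.3) by c₀ε²(‖∇u‖² + ‖u‖²). For ε = 1/c₀ small enough, this forces u = 0. Each ball imposes eight real conditions, so the lemma follows. ∎

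This lemma bounds the kernel as Proposition 3.2 requires.

**c) Heat kernels**

In this subsection, P and P′ denote either the two Dirac operators D_A and D_{A₀}, or the two operators $L_{(A,s\psi)}$ and $L_{(A_0,s\psi_0)}$ for some s ∈ [0, 1]. The Schwartz kernel of h(P) on the diagonal is written h(P)(x).

**Lemma 5.3**: *Let h(ζ) be either $e^{-t\zeta^2}$ or $\zeta e^{-t\zeta^2}$, with 1/ρ ≤ t ≤ ρ.*

- *Both |h(P)(x)| and |h(P′)(x)| are at most c₀ρ³. When t = 1, they are at most c₀.*
- *Suppose that the bundles are identified over B(x, 2ρ), and that P − P′ is there an endomorphism with C¹⁰⁰ norm at most θ ≤ c₀. Then |h(P)(x) − h(P′)(x)| ≤ c₀ρ³(θ + 1/r).*

***Proof of Lemma 5.3***: The coefficients are uniformly bounded. So for |n| ≤ 4, the Sobolev Hⁿ norm is uniformly equivalent to ‖(1 + P²)^{n/2}·‖. By the Sobolev inequality, a kernel is bounded pointwise by c₀ times the norm of its operator from H⁻² to H². Hence

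$$|h(P)(x)|\le c_0\sup_\zeta\,(1+\zeta^2)^2|h(\zeta)|,\tag{5.4}$$

and likewise for P′. This gives the first bullet.

For the second, let χ be a cutoff function that equals 1 on B(x, ρ), has support in B(x, 2ρ), and has bounded derivatives. Set W = χ(P − P′) and P_v = P′ + vW for v ∈ [0, 1]. These operators all act on the bundle of P′.

Write h = h₁ + h₂ by cutting off the Fourier transform, so that ĥ₁ has support in [−ρ/2, ρ/2] and ĥ₂ vanishes on [−ρ/4, ρ/4]. The operators P and P₁ agree on B(x, ρ). Finite propagation speed [CGT] therefore gives h₁(P)(x) = h₁(P₁)(x). Because ρ²/t ≥ ρ, the Gaussian decay of ĥ and (5.4) bound both h₂(P)(x) and h₂(P₁)(x) by c₀/r.

It remains to compare P₁ with P₀ = P′. Duhamel's formula reads

$$\frac{d}{dv}e^{-tP_v^2}=-\int_0^te^{-(t-u)P_v^2}(P_vW+WP_v)\,e^{-uP_v^2}\,du.$$

One of the two heat operators runs for time at least t/2, and so gains six derivatives at a cost of c₀(1 + t⁻³). Multiplication by W has norm at most c₀θ on each Hⁿ with |n| ≤ 4. It follows, for both choices of h, that the v-derivative of h(P_v) has norm at most c₀θρ³ from H⁻² to H². Integrate over v. ∎

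Short times are needed only for Dirac operators. For 0 < t ≤ 1,

$$\mathrm{tr}\,(De^{-tD^2})(x)=\sum_{0\le n<40}e_n(x)\,t^{n+1/2}+O(t^{40}).\tag{5.5}$$

Here each e_n is a universal polynomial, without constant term, in the curvatures of the metric and the connection and their covariant derivatives of order less than 90. This is the standard heat expansion [BGV], whose remainder is uniform under bounded geometry [R]. The absence of the terms with negative powers of t is a theorem of Bismut and Freed [BF].

**d) A formula for Ψ**

For a self-adjoint elliptic operator P and t > 0, set

$$\xi_t(P)=\tfrac12\sum_\zeta\mathrm{sign}(\zeta)\,\mathrm{erfc}(\sqrt t\,|\zeta|).$$

The sum is over the eigenvalues, with sign(0) = 1. Note that $|\xi_t(P)|\le\mathrm{Tr}\,e^{-tP^2}$.

Each summand jumps by 1 when its eigenvalue crosses zero upward. Elsewhere it has derivative $-\sqrt{t/\pi}\,e^{-t\zeta^2}$. This gives the formula, used by Getzler [G],

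$$\mathrm{sf}\{P_s\}=\xi_t(P_1)-\xi_t(P_0)+\sqrt{t/\pi}\int_0^1\mathrm{Tr}\,(\dot P_se^{-tP_s^2})\,ds.\tag{5.6}$$

For a Dirac operator, the heat formula for the eta invariant gives

$$\xi_0(D)=\xi_t(D)+\frac1{2\sqrt\pi}\int_0^tu^{-1/2}\,\mathrm{Tr}\,(De^{-uD^2})\,du.\tag{5.7}$$

Insert (5.6) and (5.7), with t = ρ, into the definition of Ψ. The terms ξ_ρ(D_A) cancel, leaving

$$\Psi(\mathfrak c)=\xi_\rho(L_{\mathfrak c})-\xi_\rho(S)+\int_Y\mathfrak p_{\mathfrak c},\tag{5.8}$$

where

$$\mathfrak p_{\mathfrak c}(x)=\frac1{2\sqrt\pi}\int_0^\rho u^{-1/2}\,\mathrm{tr}\,(D_Ae^{-uD_A^2})(x)\,du+\sqrt{\rho/\pi}\int_0^1\mathrm{tr}\,\big(\mathcal Z_\psi e^{-\rho L_{(A,s\psi)}^2}\big)(x)\,ds.$$

The same formula holds for the model, with the same term ξ_ρ(S).

**Lemma 5.4**: *|Ψ(𝔠₀)| ≤ c₀V.*

***Proof of Lemma 5.4***: The number ξ₀(D_{A₀}) does not change when the metric is scaled. Compute it in the original metric g, using (5.7) with t = 1. The bounds (5.4) and (5.5) hold in that metric also, and they give |ξ₀(D_{A₀})| ≤ c₀V.

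By (5.2), the square of $L_{(A_0,s\psi_0)}$ is at least 2s² − c₀sr^{−1/2}. So eigenvalues cross zero only while s ≤ c₀r^{−1/2}. In this range, the operator differs from S ⊕ D_{A₀} by at most c₀r^{−1/2} in norm. The spectral flow is thus bounded by the number of eigenvalues of S ⊕ D_{A₀} in [−c₀r^{−1/2}, c₀r^{−1/2}].

In the metric g, these are the eigenvalues in [−c₀, c₀]. Their number is at most c₀ times the heat trace at time 1, which is at most c₀V. ∎

**e) The comparison**

***Proof of Proposition 3.2***: Subtract the two versions of (5.8) and use Lemma 5.4. This gives

$$|\Psi(\mathfrak c)|\le c_0V+|\xi_\rho(L_{\mathfrak c})|+|\xi_\rho(L_{\mathfrak c_0})|+\int_Y|\mathfrak p_{\mathfrak c}-\mathfrak p_{\mathfrak c_0}|.\tag{5.9}$$

Three steps bound the right side.

<u>Step 1</u>: If |ζ| ≥ 1, then $e^{-\rho\zeta^2}\le e^{1-\rho}e^{-\zeta^2}$. By Lemma 5.3, the eigenvalues with |ζ| ≥ 1 contribute at most $c_0e^{-\rho}r^{3/2}V\le c_0V$ to either ξ_ρ term. The model has no other eigenvalues, and Lemma 5.2 counts the others for 𝔠. The two ξ_ρ terms in (5.9) therefore add up to at most c₀r^{1/2}M.

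<u>Step 2</u>: Define

$$\bar m(x)=r^{-1}+\int_{B(x,3\rho)}|w|.$$

This step proves that

$$|\mathfrak p_{\mathfrak c}(x)-\mathfrak p_{\mathfrak c_0}(x)|\le c_0\rho^5\,\bar m(x).\tag{5.10}$$

Each density is at most c₀ρ⁴, by the first bullet of Lemma 5.3 and by (5.5). So (5.10) holds where m̄(x) > m₀.

Suppose then that m̄(x) ≤ m₀. Lemma 5.1 applies at every point of B(x, 2ρ). The single section α/|α| identifies 𝕊 with 𝕊₀ over this whole ball. Under this identification, a and ψ − ψ₀ have C¹⁰⁰ norm at most

$$\theta=c_0\,\bar m(x)^{1-\delta}\le c_0\rho\,\bar m(x),$$

where the inequality holds because m̄ ≥ 1/r.

Consider first the part of the first integral in 𝔭 with u ≥ 1/ρ, together with the second integral. By Lemma 5.3, their values for 𝔠 and 𝔠₀ differ by at most c₀ρ^{7/2}(θ + 1/r).

Consider next the part with u ≤ 1/ρ. The curvatures that enter (5.5), and their derivatives, are O(θ + 1/r) at x for both A and A₀. The same is then true of each e_n(x). The remainder in (5.5) contributes at most c₀ρ⁻⁴⁰ = c₀/r. So this part is O(θ + 1/r) for each of the two densities. This proves (5.10).

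<u>Step 3</u>: Balls of radius 3ρ have volume at most c₀ρ³. By Fubini's theorem and (5.1),

$$\int_Y\bar m\le r^{1/2}V+c_0\rho^3r^{1/2}M.$$

The last term in (5.9) is thus at most c₀ρ⁸r^{1/2}M = c₀r^{7/10}M. With Step 1, this gives |Ψ(𝔠)| ≤ c₀r^{3/4}M. Together with Lemma 5.2, this proves Proposition 3.2. ∎

## Appendix: Proof of Theorem 2

The examples are boundaries of plumbings. They are built by a toric gluing of the sort used by Gay and Stipsicz [GS] and by Li and Mak [LM]. The point is to find a plumbing whose fibers are exponentially long while its bases have area about 1. The construction has four parts.

*Part 1*: Fix m ≥ 1. Form a graph with vertices (i, ±) for 0 ≤ i ≤ m. Join (i, +) to (i, −) by one edge. For each sign and each i < m, join (i, ±) to (i + 1, ±) by four edges. Every vertex has valence 5 or 9.

Set a_v = 1 for v = (0, +), set a_v = −2 for v = (0, −), and set a_v = 0 otherwise. Let H = (m + 1)4^m, and define T_{(i,±)} = s_i ± x_i, where

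$$x_i=2^{-i}H+2^{i-1}(m+1),\qquad s_i=3H-\frac{m+1}{2}-\frac{m(m+1)-(m-i)(m-i+1)}{8}.$$

These numbers obey H ≤ T_v ≤ 5H. They also obey

$$\sum_{\text{edges }vv'}(T_{v'}-T_v)+a_vT_v=1\qquad\text{for every vertex }v.\tag{A.1}$$

For 1 ≤ i ≤ m, this follows from the identities

$$4(s_{i+1}-2s_i+s_{i-1})=1,\qquad4(x_{i+1}+x_{i-1})=10x_i,\qquad s_{m+1}=s_m,\qquad x_{m+1}=x_m.$$

For i = 0, it follows from

$$4(s_1-s_0)=-m,\qquad4x_1-6x_0=m+1-4H,\qquad s_0+x_0=4H,\qquad s_0-x_0=2H-m-1.$$

For each v, choose integers k_{v,e}, indexed by the edges e at v, whose sum is a_v minus the valence. Then (A.1) says that the numbers c_{v,e} = T_{v′} + k_{v,e}T_v, where e joins v to v′, add up to 1 at each vertex.

*Part 2*: Let ε = 1/20. For each of the two valences n, fix a sphere with n holes. Give it an area form ω of total area 1 − nε, and give it a metric. Near each boundary circle, require coordinates y ≤ −ε and φ ∈ ℝ/ℤ in which the area form is dy∧dφ and the metric is dy² + dφ².

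Let Σ_v be the copy for the vertex v, with its boundary circles labeled by the edges at v. The numbers c_{v,e} − ε add up to the area. So ω has a primitive α_v that equals (c_{v,e} + y)dφ near each boundary circle. On Σ_v × ℝ/ℤ, set

$$\lambda=T_v\,d\theta+\alpha_v.$$

Next fix a smooth, regular curve (p(y), q(y)), for |y| ≤ ε, with p′ ≤ 0 ≤ q′. Require it to equal (0, y) near y = −ε and (−y, 0) near y = ε. For each edge e from v to v′, take a copy of [−ε, ε] × (ℝ/ℤ)² with the form

$$\lambda=(T_v+p)\,d\theta_v+(T_{v'}+q)\,d\theta_{v'}.$$

Glue it at y = −ε to the piece for v, by θ_v = θ + k_{v,e}φ and θ_{v′} = φ. Glue it in the symmetric way at y = ε. The forms match.

On the edge piece, the function

$$D=(T_v+p)\,q'-(T_{v'}+q)\,p'$$

is bounded above and below by fixed positive multiples of H. So λ is a contact form on the resulting closed, connected manifold. Call it λ_m.

*Part 3*: The closed orbits in a vertex piece cover the fibers, which have period T_v ≥ H. On an edge piece, the Reeb field is

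$$R=D^{-1}(q'\,\partial_{\theta_v}-p'\,\partial_{\theta_{v'}}).$$

Both coefficients are non-negative. A closed orbit there thus has period n(T_v + p) + n′(T_{v′} + q), with n and n′ non-negative integers that are not both zero. Hence sys(λ_m) ≥ H − 1.

Each piece has volume comparable to H, so vol(λ_m) is comparable to (m + 1)H. Since H ≥ 4^m, the inequality in Theorem 2 follows.

*Part 4*: It remains to check that the forms are uniformly tame. On a vertex piece, use the metric that is the sum of λ² and the fixed metric on Σ_v. On an edge piece, use

$$\lambda^2+dy^2+\vartheta^2,\qquad \vartheta=p'\,d\theta_v+q'\,d\theta_{v'}.$$

These metrics match along the gluing tori. It suffices to find, about each point, an embedded coordinate cube of fixed size in which the metric and λ have bounded derivatives, and in which the metric and λ∧dλ are uniformly nondegenerate.

Over a small disk in Σ_v, write α_v = α′ + dh, where α′ is a fixed local primitive of ω. Use the coordinates on the disk together with x₃ = T_vθ + h. Then λ = dx₃ + α′, so neither λ nor the metric depends on m. The cube embeds because T_v ≥ 1.

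At a point of an edge piece with y = y₀, consider the constant vector fields R and

$$X=D^{-1}\big((T_v+p)\,\partial_{\theta_{v'}}-(T_{v'}+q)\,\partial_{\theta_v}\big),$$

both evaluated at y₀. They are dual to λ and ϑ at y₀. Their coefficients are bounded independently of m, because all of the T_v are comparable to H.

Use y together with the linear coordinates x₂ and x₃ along X and R. A cube of fixed size embeds, and dθ_v and dθ_{v′} are bounded, constant combinations of dx₂ and dx₃. In these coordinates,

$$\lambda=dx_3+(p-p(y_0))\,d\theta_v+(q-q(y_0))\,d\theta_{v'},$$

$$\vartheta=dx_2+(p'-p'(y_0))\,d\theta_v+(q'-q'(y_0))\,d\theta_{v'}.$$

All derivatives of these forms are bounded independently of m, and the metric is Euclidean at the center of the cube. The form λ∧dλ is ±D(y)/D(y₀) times the coordinate volume form. The same formulas hold a fixed distance into the adjoining collars, so these cubes also cover the gluing tori. Thus every λ_m is Λ-tame for a single Λ. ∎
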